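\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\def\ls{\lesssim} \def\gs{\gtrsim} \def\la{\langle} \def\ra{\rangle}
\def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Z{\mathbb{Z}} \def\PP{\mathbb{P}}
\def\g{\mathfrak{g}} \def\M{\mathsf{M}} \def\q{\mathsf{q}}
\def\cD{\mathcal{D}} \def\cN{\mathcal{N}} \def\cL{\mathcal{L}} \def\cV{\mathcal{V}}
\def\cK{\mathcal{K}} \def\cG{\mathcal{G}} \def\cS{\mathcal{S}} \def\eps{\epsilon}
\DeclareMathOperator{\dv}{div} \DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition} \newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark} \newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Small energy scattering for the Yang-Mills-Higgs system]{Small energy scattering for the Yang-Mills-Higgs system with complete symmetry breaking in two and three dimensions}
\author{Claude}
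\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that small energy solutions of the Yang-Mills-Higgs system with complete symmetry breaking scatter to free massive waves in space dimensions two and three, provided the masses are non-resonant. Beyond finite energy, no decay, symmetry or regularity is assumed. For the abelian Higgs model and the $SU(2)$ doublet model, the condition on the masses is $m_H<2m_W$.
\end{abstract}

\maketitle

\section{Introduction}

The Yang-Mills-Higgs (YMH) system couples a gauge field to a scalar field whose potential is minimal away from the origin. It is the classical model for the mechanism by which gauge bosons acquire mass, see Higgs \cite{Hi}. Its simplest instance is the relativistic Ginzburg-Landau model of superconductivity.

Let $n\in\{2,3\}$ and give $\R^{1+n}$ the signature $(-,+,\dots,+)$. Let $E$ be a Euclidean space, $G\subset O(E)$ a compact group with an invariant inner product on its Lie algebra $\g$, and $\cV$ a $G$-invariant polynomial on $E$ of degree at most four. For $v,w\in E$ define $v\diamond w\in\g$ by $\la v\diamond w,\alpha\ra=\la\alpha v,w\ra$. The unknowns $A_\mu:\R^{1+n}\to\g$ and $\phi:\R^{1+n}\to E$ solve
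\begin{equation}\label{YMH}
D^\mu F_{\mu\nu}=\phi\diamond D_\nu\phi,\qquad D^\mu D_\mu\phi=\nabla\cV(\phi).
\end{equation}
Here $D_\mu=\partial_\mu+A_\mu$, with $A_\mu$ acting on $\g$ by the bracket, and $F_{\mu\nu}=[D_\mu,D_\nu]$. An initial data set is
\[
(A_j,F_{0j},\phi,D_0\phi)|_{t=0}=(a_j,b_j,\phi_0,\phi_1)\in H^1_{loc}\times L^2\times H^1_{loc}\times L^2,
\]
subject to the Gauss law $D_jb_j+\phi_0\diamond\phi_1=0$. Its energy is
\[
\int_{\R^n}\tfrac12\sum_{\mu<\nu}|F_{\mu\nu}|^2+\tfrac12\sum_\mu|D_\mu\phi|^2+\cV(\phi)\,dx.
\]
Gauge transformations $g\in H^2_{loc}(\R^n;G)$ act on data sets and preserve the energy. We assume that the symmetry is completely broken:
\begin{itemize}
\item[(H1)] There is $\phi_*\in E$ with trivial stabilizer such that $\cV(\phi_*)=0$ and $\cV(v)\gs\dist(v,G\phi_*)^2$ for all $v\in E$.
\end{itemize}
Let $T:\g\to E$ be the injective map $T\alpha=\alpha\phi_*$. Define the positive definite operator $\M$ by
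\[
\M^2=T^*T\ \text{ on }\g,\qquad \M^2=TT^*+\nabla^2\cV(\phi_*)\ \text{ on }E.
\]
Its eigenvalues are the \emph{masses}. Since $\nabla^2\cV(\phi_*)T=0$, we have $\M T=T\M$. Our non-resonance condition says that no particle can decay into two others:
\begin{itemize}
\item[(H2)] The forms $\la[\alpha,\beta],\gamma\ra$, $\la\alpha v,w\ra$ and $\nabla^3\cV(\phi_*)(v,w,z)$ vanish on each triple of eigenvectors of $\M$ whose masses violate the strict triangle inequality $2\max m_i<m_1+m_2+m_3$.
\end{itemize}
The main examples are $U(1)$ acting on $\C$ and $SU(2)$ acting on $\C^2$, with $\cV=\lambda(|\phi|^2-1)^2$. The second is the bosonic electroweak model at zero mixing angle. In both there is a mass $m_H$ on $\R\phi_*$ and a mass $m_W$ on $\g$ and $T\g$. The three forms vanish when exactly two arguments are multiples of $\phi_*$, so (H2) holds if $m_H<2m_W$. This includes the measured values $m_H\approx125$ GeV, $m_W\approx80$ GeV, and the self-dual abelian model, where $m_H=m_W$.

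Global existence for YMH systems has long been understood. We refer to Eardley and Moncrief \cite{EM} and Burzlaff and Moncrief \cite{BM} for regular data, and to Klainerman and Machedon \cite{KM2,KM3} and Keel \cite{Ke} for the finite energy theory in three dimensions. These arguments iterate a local result and do not describe the solution for large times.

The asymptotic results we know of require regular data that decay in space. For the abelian model, stability of the vacuum was proved by Tsutsumi \cite{Ts}. It was revisited by Dong, LeFloch and Wyatt \cite{DLW}, who treat compactly supported data for $n=3$ and include a Dirac field. Recently L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{LPPSS} proved stability of the self-dual vortex under equivariant perturbations in weighted spaces. For massless fields see Wei, Yang and Yu \cite{WYY}. Without spatial decay, Schottdorf \cite{Sc} proved scattering for non-resonant quadratic Klein-Gordon systems whose nonlinearity contains no derivatives; see also Delort and Fang \cite{DF}. The system \eqref{YMH} is not of this kind, because of the term $A^\mu\partial_\mu\phi$.

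We work in the gauge
\begin{equation}\label{gauge}
\dv A+T^*u=0,\qquad u:=\phi-\phi_*,
\end{equation}
where $\dv A=\partial_jA_j$. This is the vacuum case of the gauge used by Stuart \cite{St} and in \cite{LPPSS}. Put $\Psi=(A_1,\dots,A_n,u)$, $\Psi[t]=(\Psi(t),\partial_t\Psi(t))$ and $\Box=\partial_t^2-\Delta$. Our result is the following.

\begin{thm}\label{main}
Let $n\in\{2,3\}$ and assume (H1), (H2). There is $\eps_0>0$ such that every data set of energy $\eps^2\le\eps_0^2$ is gauge equivalent to the data of a global solution of \eqref{YMH}, \eqref{gauge} with
\[
\sup_{t}\big(\|\Psi[t]\|_{H^1\times L^2}+\|A_0(t)\|_{H^1}\big)\ls\eps .
\]
This solution scatters: there are solutions $\Psi_\pm$ of $(\Box+\M^2)\Psi_\pm=0$ such that
\[
\lim_{t\to\pm\infty}\big(\|(\Psi-\Psi_\pm)[t]\|_{H^1\times L^2}+\|A_0(t)\|_{H^1}\big)=0 .
\]
\end{thm}

The uniqueness class is that of Proposition \ref{local}. Remark \ref{proca} restates the asymptotics in terms of a free Proca field and a free Higgs boson. To our knowledge, scattering in the energy space was not known for any of these models. Note that small energy does not keep $\phi$ away from zero, so the unitary gauge is not available. We make no claim when (H2) fails or when part of the symmetry is unbroken.

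Let us describe the proof. As in \cite{Sc} and Bejenaru and Herr \cite{BH}, we use non-resonance through modulation bounds in $U^2$ and $V^2$ spaces, instead of a normal form \cite{Sh}. Together with the null structure, this handles all quadratic interactions but one. The exception is $A^\mu_M\partial_\mu\Psi_N$ with frequencies $M\ll N$, when $A_M$ is far from its mass shell. There the $L^2$ modulation bound loses a power of $N$.

Bejenaru and Borges \cite{BB} met such a loss for the Dirac-Klein-Gordon system. They removed it by observing that the off-shell part of a wave is produced by the nonlinearity, and hence obeys better estimates. We use this principle, as well as a variant of their kernel bound \cite[Lemma 3.2]{BB}. Their mixed Lebesgue norms still cost some regularity at high frequency, and we can afford no loss there. We therefore estimate directly the norm $Y_M$ of the operator $A^\mu_M\partial_\mu$ on high frequency waves.

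A high frequency wave essentially sees only the component $A_L$ along its own null direction $L$. The equation for $A_L$ has a cancellation of the type found by Machedon and Sterbenz \cite{MS} and used in \cite{KST,Ga}. We exploit it by decomposing in the frequency of the derivative $L$. One term resists this treatment, and we bound it by $Y_{M'}$ with $M'<M^{1/4}$. The estimate then closes by induction on $M$.

Section \ref{s2} fixes the gauge, constructs local solutions and bounds the resonance function. Section \ref{s3} contains the function spaces and the bilinear estimates. In Section \ref{s4} we prove the nonlinear estimates and Theorem \ref{main}.

\section{Notation and reductions}\label{s2}

\subsection{Notation}
Implicit constants depend only on the model. We fix $\delta=\frac1{100}$ and an even $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. The letters $M,N,N_i\ge1$ and $W,\nu,\sigma>0$ denote dyadic numbers. We write $f_N=P_Nf$ for the inhomogeneous Littlewood-Paley pieces. A function \emph{has frequency $N$} if its spatial Fourier support lies in $\{\la\xi\ra\sim N\}$.

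The norms $\|\cdot\|_2$, $\|\cdot\|_4$ and all unmarked integrals are over $\R^{1+n}$, and $\|\Psi[t]\|$ is the norm in $H^1\times L^2$. Expressions such as $\Lambda\Psi$ or $\Psi^3$ stand for constant coefficient multilinear maps. If $\omega$ is a unit vector, then $\xi_\perp=\xi-(\omega\cdot\xi)\omega$.

\subsection{The reduced system}
Let $\Lambda=\partial_tA_0$, so that \eqref{gauge} gives $\partial^\mu A_\mu=-\Lambda-T^*u$. Put
\[
\q(\Psi,\Psi')=-[A_j,A_j']-u\diamond u',\qquad \mathsf S(u)\alpha=T^*(\alpha u)+u\diamond T\alpha+u\diamond\alpha u .
\]
The form $\q$ is antisymmetric. In the gauge \eqref{gauge} the system reads
\begin{equation}\label{sys}
(\Box+\M^2)A_\nu=J_\nu+\partial_\nu\Lambda,\qquad(\Box+\M^2)u=J_H-T\Lambda,
\end{equation}
where
\begin{equation}\label{J}
\begin{split}
J_\nu={}&2[A^\mu,\partial_\mu A_\nu]+\q(\Psi,\partial_\nu\Psi)+[A_0,\partial_\nu A_0]-[\Lambda+T^*u,A_\nu]\\
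&+[A^\mu,[A_\mu,A_\nu]]-\mathsf S(u)A_\nu,\\
J_H={}&2A^\mu\partial_\mu u-(\Lambda+T^*u)u+A^\mu A_\mu\phi-\nabla\cV(\phi)+\nabla^2\cV(\phi_*)u .
\end{split}
\end{equation}
Let $\cD\Psi=\dv A+T^*u$. Then $\cD^*\alpha=(-\nabla\alpha,T\alpha)$ and $\cD\cD^*=\M^2-\Delta$. The orthogonal projection $\PP=I-\cD^*(\cD\cD^*)^{-1}\cD$ onto $\ker\cD$ commutes with $\M$. Set $\cN=(J_1,\dots,J_n,J_H)$ and $\cL_\Psi\alpha=-D_jD_j\alpha+\phi\diamond\alpha\phi$. Then \eqref{sys} implies
\begin{equation}\label{red}
(\Box+\M^2)\Psi=\PP\cN,\qquad\cL_\Psi A_0=\q(\Psi,\partial_t\Psi),\qquad(\M^2-\Delta)\Lambda=\cD\cN .
\end{equation}
In \eqref{red} we regard $\Lambda$ as an independent unknown. The nonlinearity has the form
\begin{equation}\label{N}
\cN=2A^\mu\partial_\mu\Psi+(\q(\Psi,\nabla\Psi),0)+\Psi^2+\Lambda\Psi+\big(\Psi^3+A_0\nabla A_0+A_0^2+A_0^2\Psi\big).
\end{equation}
When the first three terms are paired with a test function, the coefficients are the forms in (H2), composed with $T$ and $T^*$. As $\M T=T\M$, these terms only couple masses that satisfy the strict triangle inequality.

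Suppose that $\|\Psi[t]\|$ is small and $\cD\Psi=0$. The operator $\cL_\Psi-(\M^2-\Delta)$ has the form $\Psi\nabla+\Psi+\Psi^2$. By the H\"older and Sobolev inequalities it is small from $W^{2,3/2}$ to $L^{3/2}$, and from $W^{1,3/2}$ to $W^{-1,3/2}$. Hence the last two equations in \eqref{red} determine $A_0$ and $\Lambda$ at each time, as Lipschitz functions of $\Psi[t]$, and
\begin{equation}\label{ell}
\|A_0\|_{W^{2,3/2}}\ls\|\Psi\|_{L^6}\|\Psi[t]\|,\qquad\|A_0\|_{L^\infty}+\|\Lambda\|_{W^{1,3/2}}\ls\|\Psi[t]\|^2 .
\end{equation}
The $L^\infty$ bound for $n=3$ follows from Hardy's inequality, since $(\M^2-\Delta)A_0$ is $\Psi$ times an $L^2$ function. We will use that $W^{1,3/2}\subset L^2\cap L^3$.

\begin{lem}\label{data}
A data set of small energy $\eps^2$ is gauge equivalent to $(A_j,F_{0j},\phi,D_0\phi)|_{t=0}$ for some $\Psi[0]$ with $\cD\Psi[0]=0$ and $\|\Psi[0]\|\ls\eps$, where $A_0$ is given by \eqref{red}.
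\end{lem}

\begin{proof}
Let $B_k$ be the ball of radius $2$ about $k\in\Z^n$, and $\eps_k^2$ the energy in $B_k$. Uhlenbeck's theorem \cite{Uh}, \cite[Theorem B]{We} gives $g_k\in H^2(B_k;G)$ such that the transformed connection obeys $\|a^{(k)}\|_{H^1(B_k)}\ls\eps_k$. By (H1) and the diamagnetic inequality, $\|\phi_0\|_{L^4(B_k)}\ls1$, so $\|\nabla(g_k\phi_0)\|_{L^2(B_k)}\ls\eps_k$. By the Poincar\'e inequality and (H1), we can multiply $g_k$ by a constant to achieve $\|g_k\phi_0-\phi_*\|_{H^1(B_k)}\ls\eps_k$.

On $B_k\cap B_l$ the function $h=g_lg_k^{-1}$ satisfies $\nabla h=ha^{(k)}-a^{(l)}h$. Also $|h-1|\ls|h\phi_*-\phi_*|$, because the stabilizer is trivial. Thus $\|h-1\|_{H^2(B_k\cap B_l)}\ls\eps_k+\eps_l$. Let $(\rho_l)$ be a periodic partition of unity subordinate to $(B_l)$, and $\pi$ the nearest point projection onto $G$ in the space of matrices. Put $g=\pi(\sum_l\rho_lg_l)$. On $B_k$ we have $g=\pi(\sum_l\rho_lg_lg_k^{-1})g_k$. So $\|\Psi(0)\|_{H^1}\ls\eps$ in the gauge $g$.

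Next apply a gauge transformation $e^\chi$. The resulting value of $\cD\Psi\in L^2$ is a smooth function of $(\chi,\Psi)\in H^2\times H^1$, and its $\chi$-derivative at the origin is $\M^2-\Delta$. The implicit function theorem gives $\cD\Psi(0)=0$ with the same bound.

Finally set $\partial_t\Psi(0)=(b_j+D_jA_0,\phi_1-A_0\phi_0)$. By the Gauss law, $\cD\partial_t\Psi(0)=0$ is equivalent to
\[
(\M^2-\Delta)A_0=\partial_j[a_j,A_0]-T^*(A_0u)-[a_j,b_j]-u\diamond\phi_1 .
\]
This has a solution of size $O(\eps^2)$ in $W^{2,3/2}\cap L^\infty$, as in \eqref{ell}. The identity
\[
D_jb_j+\phi_0\diamond\phi_1=\cD\partial_t\Psi+\cL_\Psi A_0-\q(\Psi,\partial_t\Psi)
\]
shows that this $A_0$ agrees with the one in \eqref{red}.
\end{proof}

Let $\cS$ be the space of $\Psi$ on $[0,1]$ with $\Psi[\cdot]\in C(H^1\times L^2)$, $\Box\Psi\in L^2_{t,x}$ and $\cD\Psi=0$, with the natural norm.

\begin{pro}\label{local}
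If $\cD\Psi[0]=0$ and $\|\Psi[0]\|$ is small, then \eqref{red} has a unique solution in a small ball of $\cS$. It satisfies $\Lambda=\partial_tA_0$ and solves \eqref{YMH}.
\end{pro}

\begin{proof}
By the contraction principle, existence and uniqueness follow from the bound $\|\PP\cN\|_{L^2_{t,x}}\ls\|\Psi\|_\cS^2$ and its version for differences. By \eqref{ell}, all terms in \eqref{N} are bounded in $L^2_x$ at each time, except $A_j\partial_j\Psi$ and $\q(\Psi,\nabla\Psi)$. For $n=2$ these two are controlled by the Strichartz estimate $\|\Psi\|_{L^5_tL^\infty_x}\ls\|\Psi\|_\cS$.

For $n=3$ we use the estimates of Klainerman and Machedon \cite{KM1,KM2} for $Q_{jk}(f,g)=\partial_jf\partial_kg-\partial_kf\partial_jg$:
\[
\|Q_{jk}(|D|^{-1}f,g)\|_{L^2_{t,x}}+\||D|^{-1}Q_{jk}(f,g)\|_{L^2_{t,x}}\ls\prod_{h=f,g}\big(\|h[0]\|+\|\Box h\|_{L^1_tL^2_x}\big).
\]
They control the contribution of the divergence-free part of $A$, and the divergence-free part of $\q(\Psi,\nabla\Psi)$. The curl-free part of $A$ lies in $H^2\subset L^\infty$ by \eqref{gauge}. The low frequencies of $\q(\Psi,\nabla\Psi)\in L^{3/2}_x$ lie in $L^2_x$. At high frequencies its curl-free part is $\nabla\chi$ with $\chi\in L^2_x$, and $\PP(\nabla\chi,0)=\PP(0,T\chi)$. This proves the bound, and differences are estimated in the same way.

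It remains to show that $r=\Lambda-\partial_tA_0$ vanishes. By antisymmetry,
\[
\partial_t\q(\Psi,\partial_t\Psi)=\partial_j\q(\Psi,\partial_j\Psi)+\q(\Psi,\Box\Psi)\in L^2_tW^{-1,3/2}.
\]
Also $(\partial_t\cL_\Psi)A_0\in L^\infty_tL^{6/5}\subset L^\infty_tW^{-1,3/2}$. Taking difference quotients in the equation for $A_0$ gives $\partial_tA_0\in L^2_tW^{1,3/2}$.

Let $\mathcal E_\nu$ and $\mathcal E$ be the left minus the right sides of the two equations in \eqref{YMH}. The computation that led to \eqref{red} shows that $\mathcal E_0=0$, $\mathcal E_j=-D_jr$ and $\mathcal E=r\phi$. Every smooth field satisfies $D^\nu\mathcal E_\nu+\phi\diamond\mathcal E=0$. Since $H^1_{loc}(\R^{1+n})\subset L^4_{loc}$, this identity extends by density to fields in $H^1_{loc}(\R^{1+n})$, in the sense of distributions. In our case it says $\cL_\Psi r=0$, so $r=0$.
\end{proof}

\subsection{Resonance analysis}
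Write $\la\xi\ra_m=(m^2+|\xi|^2)^{1/2}$. The next bound is of the same type as \cite[Lemma 2.2]{BH}.

\begin{lem}\label{res}
Let $\xi_1+\xi_2+\xi_3=0$, $\min\la\xi_i\ra\sim M$ and $\max\la\xi_i\ra\sim N$. Assume that $m_1,m_2,m_3>0$ satisfy the strict triangle inequality, or that $N/M$ is sufficiently large. Then for all signs
\[
\Big|\sum_i\pm\la\xi_i\ra_{m_i}\Big|\gs\frac1M+\frac{|\xi_1\wedge\xi_2|^2}{MN^2}.
\]
In particular, if the left side is $O(W^2/M)$, then $W\gs1$ and $|\xi_1\wedge\xi_2|\ls WN$.
\end{lem}

\begin{proof}
In the first case choose non-collinear $y_i\in\R^2$ with $|y_i|=m_i$ and $\sum y_i=0$. The vectors $\zeta_i=(\xi_i,y_i)$ form a triangle with sides $\la\xi_i\ra_{m_i}$. By Heron's formula, the product of the four numbers $\big||\zeta_1|\pm|\zeta_2|\pm|\zeta_3|\big|$ is
\[
4|\zeta_1\wedge\zeta_2|^2=4\big(|\xi_1\wedge\xi_2|^2+|\xi_1\otimes y_2-\xi_2\otimes y_1|^2+|y_1\wedge y_2|^2\big)\gs|\xi_1\wedge\xi_2|^2+N^2 .
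\]
Two of the four numbers are $O(M)$ and the other two are $O(N)$, which gives the claim. In the second case we may assume $\la\xi_3\ra\sim N$. Replacing $m_3$ by $\max(m_1,m_2)$ changes the sum by $O(1/N)$ and puts us in the first case.
\end{proof}

\section{Function spaces and bilinear estimates}\label{s3}

\subsection{Resolution space}
A \emph{phase} is a function $\Phi(\xi)=\pm\la\xi\ra_m$, where $m$ is a mass. A $U^p_\Phi$ atom is a function $\sum_I\mathbf 1_I(t)e^{it\Phi(D)}f_I$, where the intervals $I$ form a finite partition of $\R$ and $\sum\|f_I\|_{L^2}^p\le1$. These atoms generate $U^p_\Phi$. The space $V^2_\Phi$ consists of the right-continuous $f$ for which $e^{-it\Phi(D)}f$ is bounded and has finite quadratic variation in $L^2$. Functions may take values in a Hilbert space, and we often omit $\Phi$. The \emph{modulation} is $|\tau-\Phi(\xi)|$. The multiplier $Q_{\le d}$ has symbol $\psi((\tau-\Phi(\xi))/d)$, and $Q_{>d}=1-Q_{\le d}$. We use the following standard facts, see \cite[Section 2]{HHK} and \cite{KTV}.
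\begin{itemize}
\item[(F1)] $U^2\subset V^2\subset U^p\subset U^q\subset L^\infty_tL^2_x$ for $2<p<q$. Linear and multilinear $L^p_tL^q_x$ estimates for free waves extend to $U^p$.
\item[(F2)] Bounded spatial multipliers, space-time translations, $Q_{\le d}$ and multiplication by $\mathbf 1_{[s,t)}$ are bounded on these spaces. If $f_\kappa$ are Fourier restrictions of $f$ to boundedly overlapping sets, then $f\mapsto(f_\kappa)$ is bounded into the $\ell^2$-valued spaces, and $\sum\|f_\kappa\|_{U^2}^2\ls\|f\|_{U^2}^2$.
\item[(F3)] $\|Q_{>d}f\|_2\ls d^{-1/2}\|f\|_{V^2}$. If $f$ has modulation $\ls d$, then $\|f\|_{V^2}\ls d^{1/2}\|f\|_2$.
\item[(F4)] For $F\in L^1_tL^2_x$, the $U^2$ norm of $\int_0^te^{i(t-s)\Phi(D)}F(s)ds$ is bounded by a multiple of $\sup\{|\int\la F,Z\ra|:\|Z\|_{V^2}\le1\}$.
\item[(F5)] If $\|f\|_{V^2}\le1$ and $\lambda\ge1$, then $f=f'+f''$ with $\|f'\|_{U^2}\ls\lambda$ and $\|f''\|_{U^4}\ls e^{-\lambda}$.
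\end{itemize}
By (F5), a bilinear form with norm $C_2$ on $U^2\times U^2$ and $C_4$ on $U^4\times U^4$ has norm
\begin{equation}\label{interp}
\ls\lambda^2C_2+\lambda e^{-\lambda}C_4\qquad\text{on }V^2\times V^2 .
\end{equation}
In both dimensions we have the dispersive estimate \cite{Br,GV}
\begin{equation}\label{disp}
\|e^{it\Phi(D)}P_N\|_{L^1\to L^\infty}\ls N^2|t|^{-1}.
\end{equation}
By the $TT^*$ argument and (F1), a function $f$ of frequency $N$ therefore obeys
\begin{equation}\label{str}
\|f\|_{L^p_tL^q_x}\ls N^{2/p}\|f\|_{U^p},\qquad\tfrac1p+\tfrac1q=\tfrac12,\quad 2<p<\infty .
\end{equation}
In particular $\|f\|_4\ls N^{1/2}\|f\|_{V^2}$.

Let $\Pi_m$ be the spectral projections of $\M$. For $\Phi=\pm\la\xi\ra_m$ put $\Psi^\Phi=\frac12\Pi_m(\Psi-i\Phi(D)^{-1}\partial_t\Psi)$. Then $\Psi=\sum\Psi^\Phi$, $\partial_t\Psi=\sum i\Phi(D)\Psi^\Phi$, and
\begin{equation}\label{half}
(\partial_t-i\Phi(D))\Psi^\Phi=(2i\Phi(D))^{-1}\Pi_m(\Box+\M^2)\Psi .
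\end{equation}
If $\cD\Psi=0$, then $\cD\Psi^\Phi=0$. We measure $\Psi$ by
\begin{equation}\label{X}
c_N=N\sum_\Phi\|\Psi_N^\Phi\|_{U^2_\Phi},\qquad X=\Big(\sum_Nc_N^2\Big)^{1/2}.
\end{equation}

\subsection{Bilinear estimates}
Given a unit vector $\omega$, let $\sigma_\Phi(\xi)=(1-\omega\cdot\nabla\Phi(\xi))^{1/2}$. Since $\nabla\Phi=\xi/\Phi$, we have
\begin{equation}\label{sigma}
|\Phi-\omega\cdot\xi|=|\Phi|\sigma_\Phi^2,\qquad|\xi_\perp|^2+m^2\le2\Phi^2\sigma_\Phi^2,\qquad|\omega-\nabla\Phi|^2\le2\sigma_\Phi^2 .
\end{equation}
Suppose that $\sigma_\Phi\ge\sigma$ on the Fourier support of $f$, that $\sigma_{\Phi'}\le\sigma/2$ on that of $g$, and that one of the two supports lies in $\{|\xi_\perp|\ls W\}$. Then
\begin{equation}\label{trans}
\|fg\|_2\ls W^{\frac{n-1}2}\sigma^{-1}\|f\|_{U^2_\Phi}\|g\|_{U^2_{\Phi'}} .
\end{equation}
Indeed, along each line parallel to $\omega$ the function $\eta\mapsto\Phi(\eta)+\Phi'(\xi-\eta)$ has derivative of size $\gs\sigma^2$ on the relevant set, and takes each value there a bounded number of times. For free waves \eqref{trans} follows by Plancherel and Cauchy-Schwarz, and then (F1) applies.

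We also need an estimate in which the high frequency factor lies only in $V^2$, with no loss in that frequency. General results of this kind are due to Candy \cite{Ca}. We give a direct proof, using a bisection as in Christ and Kiselev \cite{CK}.

\begin{lem}\label{bil}
Let $f,g$ be Hilbert space valued, of frequencies $M,N$, and let $K=\min(M,N)$. Then
\[
\big\||f||g|\big\|_2\ls M^{1/2}K^{1/2+\delta}\|f\|_{U^2_\Phi}\|g\|_{U^4_{\Phi'}} .
\]
\end{lem}

\begin{proof}
If $N\le M$, use $L^4$ twice. If $M\le N\ls M^3$, apply \eqref{str} with exponents $(p,q)$ to $f$ and $(q,p)$ to $g$, where $q=4/\delta$. So let $N\gg M^3$. We may take $f$ to be a scalar free wave of norm one.

Suppose first that $g$ is free. By orthogonality we may assume that its Fourier support lies in a cube of side $M$. There $\sigma_{\Phi'}\ls M/N\ll1/M$ for a suitable $\omega$. Decompose $f$ into pieces with $\sigma_\Phi\sim\sigma$. By \eqref{sigma}, we have $1/M\ls\sigma\ls1$ and $|\xi_\perp|\ls M\sigma$ on each piece. By \eqref{trans} each piece contributes $O(M)$, so the total is $O(M^{1+\delta})$.

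Next let $g$ be a free wave of norm at most one on each of $k$ disjoint intervals $I$, and zero elsewhere. We claim that
\begin{equation}\label{logk}
\|fg\|_2^2\ls M^{2+2\delta}\log(2k).
\end{equation}
By duality we must estimate $\|\sum_IH_I\|^2_{L^2_x}$, where $H_I=\int_Ie^{-it\Phi(D)}\tilde P_M\la F,g\ra(t)\,dt$, $\|F\|_2=1$, and $\tilde P_M$ is an enlargement of $P_M$. The free case gives $\sum\|H_I\|^2\ls M^{2+2\delta}$. Let $\mathcal A$ and $\mathcal B$ be unions of some of the intervals, with $\mathcal A$ to the left of $\mathcal B$. By \eqref{disp} and Hilbert's inequality,
\[
\Big|\Big\la\sum_{I\subset\mathcal A}H_I,\sum_{I\subset\mathcal B}H_I\Big\ra\Big|\ls M^2\int_{\mathcal A}\int_{\mathcal B}\frac{\|F(t)\|_{L^2}\|F(s)\|_{L^2}}{s-t}\,ds\,dt\ls M^2\|F\|^2_{L^2((\mathcal A\cup\mathcal B)\times\R^n)} .
\]
Bisect the ordered list of intervals repeatedly. There are $O(\log2k)$ generations, and each contributes $O(M^2)$. This proves \eqref{logk}.

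Finally, a $U^4$ atom has $O(2^{4j})$ steps of size $\sim2^{-j}$. We apply \eqref{logk} to each such group and sum the series $\sum_j2^{-j}(1+j)^{1/2}$.
\end{proof}

Let $1\ls W\ls N$. We call $g\in U^2_{\Phi'}$ \emph{thin} if $\Phi'>0$ and the Fourier support of $g$ lies in $\{\omega\cdot\xi\sim N,\ |\xi_\perp|\ls W\}$. On this set $\sigma_{\Phi'}\ls W/N$. Let
\[
L=\partial_t-\omega\cdot\nabla,
\]
and let $P^L_\nu$ be a smooth projection to $|\tau-\omega\cdot\xi|\sim\nu$. It is an average of translations, hence bounded on $U^2$.

We will use Bernstein's inequality in the following form. If $F$ has frequency $\ls N_1$ and $g$ has Fourier support in $\{|\xi_\perp|\ls W\}$, then
\begin{equation}\label{bern}
\|Fg\|_{L^2_x}\le\|F\|_{L^2_{x_\perp}L^\infty_{\omega\cdot x}}\|g\|_{L^\infty_{x_\perp}L^2_{\omega\cdot x}}\ls N_1^{1/2}W\|F\|_{L^2_x}\|g\|_{L^2_x}.
\end{equation}

\begin{lem}\label{thin}
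Let $g$ be thin with $\|g\|_{U^2}\le1$. Let $f$ have frequency $N_1$ and $\|f\|_{U^2_\Phi}\le N_1^{-1}$, and put $K_1=\min(N_1,N)$. Then
\begin{equation}\label{b}
\|P^L_\nu f\cdot g\|_2\ls b(\nu,N_1):=\min\big\{K_1^\delta(K_1/N_1)^{1/2},\ W(\nu K_1)^{-1/2}\big\}.
\end{equation}
If moreover $f$ is a vector field with $\|\dv f\|_{U^2_\Phi}\ls N_1^{-1}$, then
\begin{equation}\label{good}
\|(\omega\cdot f)g\|_2\ls WN_1^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
The first bound in \eqref{b} is Lemma \ref{bil}. For the second, consider the spatial frequencies with $|\Phi-\omega\cdot\xi|\not\sim\nu$. There $P_\nu^Lf$ has modulation $\gs\nu$, and (F3) and \eqref{bern} give the bound $W(\nu N_1)^{-1/2}$. On the remaining frequencies $\sigma_\Phi\sim\sigma$ with $\sigma^2\sim\nu/N_1$, by \eqref{sigma}. If $\sigma\gg W/N$, then \eqref{trans} gives $W\sigma^{-1}N_1^{-1}\sim W(\nu N_1)^{-1/2}$. If $\sigma\ls W/N$, then the $L^4$ estimate gives $(N/N_1)^{1/2}\ls W(\nu N)^{-1/2}$.

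For \eqref{good} write $\omega\cdot\hat f=(\omega-\nabla\Phi)\cdot\hat f+\xi\cdot\hat f/\Phi$. By \eqref{sigma}, the part of $\omega\cdot f$ with $\sigma_\Phi\ls\sigma$ has $U^2$ norm $\ls\sigma N_1^{-1}$. By \eqref{trans}, each of the $O(\log2N_1)$ dyadic pieces with $\sigma\gg W/N$ contributes $WN_1^{-1}$. By the $L^4$ estimate, the rest contributes $(W/N)(N/N_1)^{1/2}$.
\end{proof}

\section{Nonlinear estimates and the proof of the main result}\label{s4}

Consider a solution on $[0,t_1]$ obtained by iterating Proposition \ref{local}, and let $\mathbf 1$ be the indicator function of $[0,t_1)$. We extend $\Psi$ to all times as a free solution, keeping $\Psi[\cdot]$ continuous. We extend $A_0$, $\Lambda$, $J_\nu$ and $\cN$ by zero. Then $\partial_tA_0=\Lambda+R$, where $R$ consists of two Dirac masses in time with coefficients $A_0(0)$ and $-A_0(t_1)$. On $\R^{1+n}$, \eqref{sys} becomes
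\begin{equation}\label{ext}
(\Box+\M^2)A_j=J_j+\partial_j\Lambda,\qquad(\Box+\M^2)A_0=J_0+\partial_t\Lambda+\partial_tR .
\end{equation}
Define $c_N$ and $X=X(t_1)$ by \eqref{X}. Since $\PP\cN\in L^1_tL^2_x$, the quantity $X(t_1)$ is finite and continuous in $t_1$. The goal of this section is the following bound.

\begin{pro}\label{apriori}
There is $\eps_1>0$, independent of $t_1$, such that $X\le\eps_1$ implies $X\ls\|\Psi[0]\|+X^2$.
\end{pro}

From now on $X\le\eps_1$. We begin with the elliptic variables.

\begin{lem}\label{L2}
We have
\begin{equation}\label{L2a}
\|P_N\cN\|_2+N\|P_N\Lambda\|_2+N^2\|P_NA_0\|_2\ls N^\delta X^2 .
\end{equation}
Moreover $\|P_N\cG\|_2\ls N^{-3/4}X^2$ if $\cG$ is any of $\mathbf 1\Psi^2$, $A_0^2$, $\Lambda$, $\nabla A_0$.
\end{lem}

\begin{proof}
We use Lemma \ref{bil} for low-high products and $L^4$ for high-high products. This gives
\[
\|P_N(\Psi\,\partial_\mu\Psi)\|_2+N\|P_N(\Psi^2)\|_2\ls N^\delta X^2 .
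\]
The terms $\Psi\nabla A_0$, $\Psi A_0$ and $\Psi^2A_0$ in the equation for $A_0$ are bounded in $L^2_{t,x}$ by $X\|A_0\|_{L^2_tH^{7/4}}$, using Sobolev embedding. By \eqref{ell} they belong to $L^2_{t,x}$ a priori, so this norm of $A_0$ is finite and can be absorbed. This proves the bound for $A_0$. In particular $\|A_0\|_{L^2_tL^\infty_x}\ls X^2$, which together with \eqref{ell} controls the terms of \eqref{N} containing $A_0$ in $L^2_{t,x}$, and $A_0^2$ in $L^2_tH^1$.

By \eqref{str}, $\Psi$ is $O(X)$ in $L^3_tL^6_x\cap L^\infty_tL^6_x$, so $\|\Psi^3\|_2\ls X^3$. Finally $\|\Lambda\Psi\|_2\ls X\|\Lambda\|_{L^2_tL^3_x}$. This is finite by \eqref{ell}, and it is absorbed by means of $\|P_N\Lambda\|_2\ls N^{-1}\|P_N\cN\|_2$ and $H^{1/2}\subset L^3$.
\end{proof}

\subsection{Trilinear estimates for dyadic pieces}

\begin{lem}\label{tri}
Let $f_i\in V^2_{\Phi_i}$ have frequency $N_i$ and norm at most one, where the three masses satisfy the strict triangle inequality. Assume that one of the $f_i$ has compact support in time. Let $M=\min N_i$ and $N=\max N_i$. Then
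\begin{equation}\label{tri1}
\Big|\int f_1f_2f_3\Big|\ls M^{1/2}N .
\end{equation}
If $f_1$ is a vector field with $\|\dv f_1\|_{V^2}\ls1$, then
\begin{equation}\label{tri2}
\Big|\int(f_1\cdot\nabla f_2)f_3\Big|\ls\min(N_2,N_3)\,M^{-1/2}\log(2M)\,N .
\end{equation}
\end{lem}

\begin{proof}
Let $I$ be the integral. For $W\le M$, let $I_W$ be the same integral with each $f_i$ replaced by $Q_{\le d}f_i$, where $d=W^2/M$. By Lemma \ref{res}, $I_W=0$ for $W\ll1$. Each of $I_W-I_{W/2}$ and $I-I_M$ is a sum of three terms in which one factor has modulation $\gs d$; for the latter we take $W=M$. We put that factor in $L^2$ and the other two in $L^4$. This gives the bound $d^{-1/2}N$, and summing over $W$ proves \eqref{tri1}.

For \eqref{tri2} we may assume $N_2\le N_3$, after integrating by parts and using \eqref{tri1}. Put $\theta=W/M$. By Lemma \ref{res}, in $I_W-I_{W/2}$ the lines spanned by the three frequencies make angles $O(\theta)$ with each other. Decompose the $f_i$ into double sectors of aperture $\theta$, so that each sector interacts with $O(1)$ others. In a sector with axis $\omega$, write
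\[
f_1\cdot\nabla f_2=(\omega\cdot f_1)(\omega\cdot\nabla f_2)+f_{1,\perp}\cdot\nabla_\perp f_2 .
\]
Here $|\omega\cdot\hat f_1|\ls\theta(|\hat f_1|+|\xi\cdot\hat f_1|)$, because $N_1^{-1}\ls\theta$, and the symbol of $\nabla_\perp$ is $O(\theta N_2)$. We sum over the sectors pointwise by Cauchy-Schwarz, and apply the $L^2$ and $L^4$ bounds to the resulting $\ell^2$-valued functions. Each $W$ contributes
\[
\theta N_2\,d^{-1/2}N=N_2M^{-1/2}N,
\]
and so does $I-I_M$. There are $O(\log2M)$ values of $W$.
\end{proof}

\subsection{The low-high interaction}
Let $\partial^\Phi=(i\Phi(D),\nabla)$, and let $C_0$ be a large constant. Fix an eigenbasis of $\M$. Define $Y_M\in[0,\infty]$ as the best constant in
\begin{equation}\label{Y}
\Big|\int A_M^\mu\,\partial^\Phi_\mu f\,\bar g\Big|\le Y_M\,N\,\|f\|_{V^2_\Phi}\|g\|_{V^2_{\Phi'}} .
\end{equation}
Here $A^\mu$ is any component in this basis, $\Phi$ and $\Phi'$ are any phases, and $N\ge C_0M$. The scalar function $f$ has Fourier support in $\{N/2\le|\xi|\le2N\}$, and $g\in V^2_{\Phi'}\cap L^1_tL^2_x$. The bound \eqref{Y} is unchanged if $A$ is translated.

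\begin{pro}\label{eik}
We have $Y_M\ls M^{-1/20}X$.
\end{pro}

\begin{proof}
Let $Y_<=\max\{Y_{M'}:M'<M^{1/4}\}$, with $Y_<=0$ for $M=1$. Since $X$ is small, the claim follows by induction on $M$ from
\begin{equation}\label{rec}
Y_M\ls M^{-1/20}X(1+Y_<).
\end{equation}
Let $I$ be the integral in \eqref{Y}, and $m$ the mass of the component $A^\mu$. We may assume that $f,g$ have norm one, that $g$ has frequency $N$, and, by conjugation, that $\Phi>0$.

\medskip
\textbf{Step 1: modulation decomposition.} For $W\le M$ put $d=W^2/M$. Let $S_{\le W}$ be the multiplier with symbol
\[
\psi\big((\tau^2-|\xi|^2-m^2)/(C_1W^2)\big),
\]
and let $S_W=S_{\le W}-S_{\le W/2}$. The large constant $C_1$ is fixed before $C_0$. At frequency $M$, the operator $S_{\le W}$ is a convolution in time with a spatial multiplier bounded by $Cd\la dt\ra^{-2}$. It is therefore bounded on each $U^2$ space. At this frequency, $||\tau|-\la\xi\ra_m|$ is $\ls d$ on the support of $S_{\le W}$ and $\sim d$ on that of $S_W$. Let
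\[
I_W=\int S_{\le W}A^\mu_M\ \partial_\mu^\Phi Q_{\le d}f\ \overline{Q_{\le d}g}.
\]
By Lemma \ref{res}, $I_W=0$ for $W\ll1$, and in general the frequencies of $f$ and $g$ in $I_W$ make an angle $O(W/N)$. Accordingly we write $f=\sum f_\kappa$, with disjoint sectors $\kappa$ of aperture $W/N$ and axis $\omega=\omega_\kappa$. We let $g_\kappa$ be the restriction of $g$ to a fixed dilate of $\kappa$. Then $f_\kappa$ interacts only with $g_\kappa$.

Expand $I_W-I_{W/2}$ and $I-I_M$ into three terms each; for the latter take $W=M$. In two of the three terms, $f$ or $g$ has modulation $\gs d$, and we put it in $L^2$. For the spatial components of $A$ we argue as for \eqref{tri2}, but estimate the product of the other two factors by Lemma \ref{bil}. This gives
\[
\frac WM\,N\,d^{-1/2}\,M^\delta X=NM^{-1/2+\delta}X .
\]
For $A_0$ we use the sectors $\kappa$, \eqref{bern} and \eqref{L2a}. This gives $Nd^{-1/2}M^{1/2}WM^{-2+\delta}X=NM^{-1+\delta}X$.

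The third term of $I-I_M$ contains $(1-S_{\le M})A_M$, $Q_{\le M}f$ and $Q_{\le M}g$. If $\Phi'>0$, only $|\tau|\ls M$ contributes to the factor $A$, and the term vanishes for large $C_1$. If $\Phi'<0$, only $|\tau|\sim N$ contributes, and all $I_W$ vanish. By \eqref{ext} and \eqref{L2a}, the part of $A_{j,M}$ with $|\tau|\sim N$ is $O(N^{-2}M^\delta X)$ in $L^2_{t,x}$. Since $\partial_tA_0=\Lambda+R$, the corresponding part of $A_{0,M}$ is a function of size $N^{-1}M^{-1+\delta}X$ in $L^2_{t,x}$ plus one of size $N^{-1}X$ in $L^1_tL^\infty_x$. The product of the other two factors is $O(N^2)$ in $L^2_{t,x}$ and $O(N)$ in $L^\infty_tL^1_x$. So this term is $O(NM^{-1+\delta}X)$.

We are left with the case $\Phi'>0$ and the $O(\log2M)$ terms
\begin{equation}\label{off}
\sum_\kappa\int S_WA_M^\mu\ \partial^\Phi_\mu f_\kappa\ \bar g_\kappa,\qquad1\ls W\le M .
\end{equation}
From here on, the operator $Q_{\le d/4}$ is included in the definition of $f_\kappa$ and $g_\kappa$.

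\medskip
\textbf{Step 2: reduction to one null component.} Let $A_L=A_0-\omega\cdot A$. Then
\begin{equation}\label{frame}
A^\mu\partial_\mu^\Phi f_\kappa=-A_L\,i\Phi(D)f_\kappa+A_j\,i(D_j-\omega_j\Phi(D))f_\kappa ,
\end{equation}
where $D_j=-i\partial_j$ in this formula. The symbol $\xi-\omega\Phi(\xi)$ is $O(W)$ on the support of $f_\kappa$. By (F3) and the $L^4$ estimate, the last term contributes $d^{-1/2}M^{-1}X\cdot WN=NM^{-1/2}X$ to \eqref{off}. Absorbing $N^{-1}\Phi(D)$ into $f$, we see that \eqref{rec} follows from
\begin{equation}\label{goal}
\Big|\sum_\kappa\int S_WP_MA_L\ f_\kappa\bar g_\kappa\Big|\ls M^{-1/15}X(1+Y_<).
\end{equation}

Let $\cK=S_WP_M(\Box+m^2)^{-1}$ and $J_L=J_0-\omega\cdot J$. By \eqref{ext},
\begin{equation}\label{sub}
S_WP_MA_L=\cK(J_L+L\Lambda+\partial_tR).
\end{equation}
The kernel of $\cK$ and its first derivatives are $O(M^C)$ in $L^1$. For a sharp bound, observe that the part of the Fourier support of $f_\kappa\bar g_\kappa$ with $|\xi|\ls M$ lies in the box
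\begin{equation}\label{box}
|\omega\cdot\xi|\ls M,\qquad|\xi_\perp|\ls W,\qquad|\tau-\omega\cdot\xi|\ls d .
\end{equation}
We may thus replace $\cK$ by its product $\cK_\kappa$ with a smooth cutoff adapted to \eqref{box}. In the variables $y=(\omega\cdot\xi/M,\ \xi_\perp/W,\ (\tau-\omega\cdot\xi)/d)$ we have
\[
W^{-2}(\tau^2-|\xi|^2-m^2)=2y_1y_3+(d/M)y_3^2-|y_2|^2-m^2W^{-2}.
\]
So the symbol of $\cK_\kappa$ is $W^{-2}$ times a uniformly smooth bump in $y$. As in \cite[Lemma 3.2]{BB}, its kernel obeys
\begin{equation}\label{ker}
|k_\kappa(t,x)|\ls W^{-2}\,\frac{d\,M\,W^{n-1}}{\la dt\ra^2\la M(t+\omega\cdot x)\ra^2\la Wx_\perp\ra^4}.
\end{equation}
Applying $L$, $\nabla_\perp$ or $\partial_t$ costs a factor $d$, $W$ or $M$, respectively. In particular, the kernel of $\cK_\kappa$ is $O(W^{-2})$ in $L^1$, and those of $L\cK_\kappa$ and $\nabla_\perp\cK_\kappa$ are $O(W^{-1})$.

We next rewrite $J_L$. On $(0,t_1)$ we have
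\[
[A^\mu,\partial_\mu A_L]=\partial^\mu[A_\mu,A_L]+[\Lambda+T^*u,A_L].
\]
Since $[A_L,A_L]=0$, we also have $[\omega\cdot A,A_L]=[A_0,A_L]$, and therefore
\[
\partial^\mu[A_\mu,A_L]=-L[A_0,A_L]+\nabla_\perp\cdot[A_\perp,A_L].
\]
Inserting this in \eqref{J}, we find that $J_L$ is the sum of the boundary term $-2[R,\omega\cdot A]$ and of terms of three types:
\[
\begin{array}{ll}
\text{(I)}&\mathbf 1\Psi\cdot L\Psi,\\
\text{(II)}&\cG A_L,\quad\cG A_0,\quad L(A_0A_L),\\
\text{(III)}&\mathbf 1\Psi\cdot A_L,\quad\nabla_\perp(\mathbf 1\Psi\cdot A_L).
\end{array}
\]
Here $\cG$ is as in Lemma \ref{L2}.

\medskip
\textbf{Step 3: the boundary and gradient terms.} At $t'\in\{0,t_1\}$, \eqref{ell} shows that $A_0$ is $O(X)$ in $W^{2,3/2}$ and that $[A_0,A]$ is $O(X)$ in $W^{1,3/2}$. Taking the $L^3_x$ norm in \eqref{ker}, we get uniformly in $\kappa$
\[
\|\cK_\kappa(\partial_tR-2[R,\omega\cdot A])(t)\|_{L^\infty_x}\ls W^{-2}(MW^2)^{2/3}M^{-1}X\sum_{t'}d\la d(t-t')\ra^{-2}.
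\]
Since $\sum_\kappa\|f_\kappa(t)\|_{L^2}\|g_\kappa(t)\|_{L^2}\ls1$, these terms contribute $O(M^{-1/3}X)$ to \eqref{goal}.

In the term $\cK L\Lambda$ we integrate by parts and write
\[
Lf_\kappa=(\partial_t-i\Phi(D))f_\kappa+i(\Phi(D)-\omega\cdot D)f_\kappa ,
\]
and likewise for $g_\kappa$. By (F3), the first summand is $O(d^{1/2})$ in $\ell^2_\kappa L^2_{t,x}$. The second has symbol $O(W^2/N)$. We use \eqref{bern} for the first and $L^4$ for the second. Since $\|\cK\Lambda\|_2\ls W^{-2}M^{-1+\delta}X$, the contribution is
\[
\ls\big(d^{1/2}M^{1/2}W+W^2\big)\|\cK\Lambda\|_2\ls M^{-1+\delta}X .
\]

\medskip
\textbf{Step 4: the terms (I)--(III) in $U^2$.} Localize the two factors in these terms to frequencies $N_1$ and $N_2$. Put
\[
N_*=\max(N_1,N_2),\qquad K=\min(N_*,N),\qquad K_i=\min(N_i,N).
\]
Then $K\gs M$, and either $N_*\sim M$ or $N_1\sim N_2$. Each term defines a bilinear form in $(f,g)$. We claim that its norm on $U^2\times U^2$ is bounded by a multiple of
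\begin{equation}\label{U2}
\text{(I)}\ \ K^{-1/3}c_{N_1}c_{N_2},\qquad\text{(II)}\ \ N_*^{-1/4}X,\qquad\text{(III)}\ \ N_*^{-1/10}X(1+Y_<).
\end{equation}
By (F2) it suffices to treat a single $\kappa$, with $f_\kappa,g_\kappa$ thin and of $U^2$ norm one. Writing $\cK_\kappa$ as a convolution, we must estimate integrals of four factors, two of which are translated. Our bilinear estimates are translation invariant, so we suppress the translations. By Lemma \ref{bil}, \eqref{good}, \eqref{bern} and \eqref{L2a},
\begin{equation}\label{AL}
\|A_{L,N_2}g_\kappa\|_2+\|A_{0,N_2}g_\kappa\|_2\ls\min(N_2^\delta,WN_2^{-1/2})X .
\end{equation}

\emph{Type (I).} Let $L$ fall on $\Psi_{N_1}$, and decompose this factor using $P^L_\nu$. Note that $L\Psi_{N_1}=\sum i(\Phi(D)-\omega\cdot D)\Psi^\Phi_{N_1}$. Hence \eqref{b} gives
\[
\|LP^L_\nu\Psi_{N_1}\cdot f_\kappa\|_2\ls\min(\nu,N_1)\,b(\nu,N_1)\,c_{N_1}.
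\]
We omit the factor $c_{N_1}c_{N_2}$ below. For $\nu\ls d$ we estimate the other pair by Lemma \ref{bil}. Since $MK_1\gs K$, these $\nu$ contribute
\[
W^{-2}\sum_{\nu\ls d}\nu^{1/2}WK_1^{-1/2}K^\delta\ls(MK_1)^{-1/2}K^\delta\ls K^{-1/2+\delta}.
\]
For $\nu\gg d$, \eqref{box} forces the other factor to have $|\tau-\omega\cdot\xi|\sim\nu$ as well. So these $\nu$ contribute
\[
W^{-2}\sum_\nu\min(\nu,N_1)\,b(\nu,N_1)\,b(\nu,N_2).
\]
The first bound in \eqref{b} gives $b(\nu,N_1)b(\nu,N_2)\ls K^{1+2\delta}/N_*$. So the range $\nu\le N_*K^{-2}$ contributes $O(K^{-1+2\delta})$. By the second bound and $K_1K_2\gs K$, each remaining $\nu$ contributes $K^{-1/2}\min(1,N_*/\nu)$. These add up to $O(K^{-1/2}\log2K)$.

\emph{Type (II).} By \eqref{bern} and Lemma \ref{L2},
\[
\|\cG_{N_1}f_\kappa\|_2\ls WN_1^{-1/4}X,\qquad\|A_{0,N_1}f_\kappa\|_2\ls\|A_{0,N_1}\|_{L^2_tL^\infty_x}\ls N_1^{-1/4}X .
\]
We multiply by \eqref{AL} and by the kernel bounds $W^{-2}$ and $W^{-1}$, respectively. In both cases the result is $O(N_1^{-1/4}N_2^{-1/2}X)$.

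\emph{Type (III).} The kernel is $O(W^{-1})$ in $L^1$. If $N_2\ge M^{1/4}$, then $N_*\ls N_2^4$. Lemma \ref{bil} and \eqref{AL} give the bound $N_1^\delta N_2^{-1/2}X\ls N_*^{-1/10}X$.

Now let $N_2<M^{1/4}$, so that $N_1\sim M$. By \eqref{b} and \eqref{AL}, the pieces $P^L_\nu\mathbf 1\Psi_{N_1}$ with $\nu>M^{-1/2}$ contribute
\[
W^{-1}\cdot WM^{-1/4}\cdot N_2^\delta X\ls M^{-1/4+\delta}X .
\]
Let $h$ be the rest of $\mathbf 1\Psi_{N_1}$. By \eqref{box} we may restrict $h$ to $|\xi_\perp|\ls W+N_2$. We regard $H=\bar hg_\kappa$ as a new high frequency wave. On its Fourier support,
\[
\omega\cdot\xi\sim N,\qquad|\xi_\perp|\ls W+N_2,\qquad|\tau-\omega\cdot\xi|\ls M^{-1/2}+d .
\]
Its modulation is therefore $\ls M^{-1/2}+d+(W+N_2)^2/N\ls W^2M^{-1/2}$. By Lemma \ref{bil} and (F3),
\[
\|H\|_2\ls M^\delta X,\qquad\|H\|_{V^2_{\Phi'}}\ls WM^{-1/4+\delta}X .
\]
Also $H\in L^1_tL^2_x$, because $h$ decays rapidly in time. We apply \eqref{frame} to $(i\Phi(D))^{-1}f_\kappa$. We estimate the full contraction by \eqref{Y} at frequency $N_2$, and the remainder by Lemma \ref{bil}. This yields
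\[
W^{-1}\Big|\int A_{L,N_2}f_\kappa\bar H\Big|\ls W^{-1}Y_{N_2}\|H\|_{V^2}+N^{-1}N_2^\delta X\|H\|_2\ls M^{-1/4+\delta}X(1+Y_<).
\]
The proof of \eqref{U2} is complete.

\medskip
\textbf{Step 5: passage to $V^2$ and summation.} On $U^4\times U^4$ the same forms obey crude bounds. To see this, use $\cK$ instead of $\cK_\kappa$ and take absolute values. Bound $|L\Psi|$ by $|\partial_{t,x}\Psi|$ and $|A_L|$ by $|A_0|+|\Psi|$, and sum over $\kappa$ pointwise. Then apply Lemma \ref{bil} to the $\ell^2$-valued functions $(f_\kappa)$ and $(g_\kappa)$, placing $\cG$ and $A_0$ in $L^2_tL^\infty_x$. For type (I) the result is
\[
M^CN_1K^{2\delta}(K_1/N_1)^{1/2}(K_2/N_2)^{1/2}c_{N_1}c_{N_2}\ls K^{C'}c_{N_1}c_{N_2},
\]
where we used that $N_1\sim N_2$ if $N_1\gg N$. For types (II) and (III) it is $N_*^CX$.

By \eqref{interp}, the bounds \eqref{U2} hold on $V^2\times V^2$ with an extra factor $\log^2(2K)$ for type (I), and $\log^2(2N_*)$ for the others. Now sum over $N_1$ and $N_2$. For type (I) we use $K\gs M$, and Cauchy-Schwarz when $N_1\sim N_2$; the sum is $O(M^{-1/5}X^2)$. For the other two types the sum is $O(M^{-1/15}X(1+Y_<))$. This proves \eqref{goal}.
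\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
By \eqref{half} and (F4), it suffices to show that $|\int\la\cN,Z\ra|\ls X^2$ for finite sums $Z=\sum Z_N$ of the following kind. The function $Z_N$ has frequency $N$ and takes values in the eigenspace belonging to a fixed phase $\Phi'$. The norms $z_N=\|Z_N\|_{V^2_{\Phi'}}$ satisfy $\sum z_N^2\le1$. Finally $Z_N=\mathbf 1\PP Z_N$, so that the divergence of the vector part of $Z_N$ is $O(z_N)$ in $V^2$. We go through the terms of \eqref{N}.

The last four terms are $O(X^2)$ in $L^1_tL^2_x$, by the $L^3_tL^6_x$ bound for $\Psi$ and Lemma \ref{L2}. This suffices, as $\|Z\|_{L^\infty_tL^2_x}\ls1$.

For $\Lambda\Psi$ we have $|\int\Lambda_{N_1}\Psi_{N_2}Z_{N_3}|\ls N_1^{-3/4}X^2\|\Psi_{N_2}Z_{N_3}\|_2$. If $N_2\sim N_3$, the last norm is $O(c_{N_2}z_{N_3})$, and we sum by Cauchy-Schwarz. Otherwise $N_1\sim\max(N_2,N_3)$, and that norm is $O(N_1^\delta X)$ by Lemma \ref{bil}. This is summable as well.

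Consider next the part of $2A^\mu_M\partial_\mu\Psi_N$ with $N\ge C_0M$. We have $\partial_\mu\Psi_N=\sum_\Phi\partial_\mu^\Phi\Psi_N^\Phi$. By Proposition \ref{eik}, this part contributes
\[
\ls\sum_MY_M\sum_{N\sim N'}c_Nz_{N'}\ls X^2 .
\]
In the rest of $A_0\partial_t\Psi$, all frequencies are $\ls M$, where $M$ is the frequency of $A_0$. By \eqref{L2a} and the $L^4$ estimate, it contributes $\ls\sum_MM^{-2+\delta}M\,X^3$.

There remain $\Psi^2$, $\q(\Psi,\nabla\Psi)$ and the rest of $A_j\partial_j\Psi$. By (H2), Lemma \ref{tri} applies to each of their dyadic pieces. The role of the vector field $f_1$ is played by $Z$ in the second term and by $A$ in the third. Let $M$ and $N$ be the smallest and the largest of the three frequencies. Passing from the $V^2$ norms of the two inputs to the numbers $c_{N_i}$ gains a factor $(MN)^{-1}$. If the test function has the smallest frequency, it gains $N^{-2}$.

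In \eqref{tri2} we have $\min(N_2,N_3)\sim M$, unless $f_1$ has much lower frequency than the other two factors. This case has already been removed for $A_j\partial_j\Psi$. For $\q(\Psi,\nabla\Psi)$ it is a case in which the gain is $N^{-2}$. So every piece is bounded by $M^{-1/2}\log(2M)$ times the product of the three numbers $c$, $c$, $z$ at the respective frequencies. We sum over $M$, and over the two comparable large frequencies by Cauchy-Schwarz, to obtain $O(X^2)$. \qed

\subsection{Proof of Theorem \ref{main}}
By time reversal it suffices to consider $t\ge0$. Choose the gauge of Lemma \ref{data}, and solve by Proposition \ref{local}. The function $X(t_1)$ is continuous and $X(0)\ls\eps$. For small $\eps$, Proposition \ref{apriori} and a continuity argument give $X(t_1)\ls\eps$ as long as the solution exists. Since $\|\Psi[t]\|\ls X(t_1)$, we can iterate Proposition \ref{local} indefinitely. The bound for $A_0$ follows from \eqref{ell}.

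The bound on $X(t_1)$ is uniform in $t_1$. Hence each $e^{-it\Phi(D)}\Psi^\Phi(t)$ has finite quadratic variation in $H^1$ on $[0,\infty)$, and so it converges in $H^1$ as $t\to\infty$. The limits define $\Psi_+$, with $\|(\Psi-\Psi_+)[t]\|\to0$ and $\cD\Psi_+=0$. By \eqref{disp} and density, $\Psi_+(t)$ tends to zero in $L^4\cap L^6$, and therefore so does $\Psi(t)$. Now \eqref{ell} gives $\|A_0(t)\|_{H^1}\to0$. \qed

\begin{rmk}\label{proca}
Write $\Psi_+=(A^+_1,\dots,A_n^+,u^+)$ and $A_0^+=0$, and put
\[
B_\mu=A^+_\mu+\M^{-2}T^*\partial_\mu u^+,\qquad h=u^+-T\M^{-2}T^*u^+ .
\]
Then $B$ is a free Proca field: $(\Box+\M^2)B_\mu=0$ and $\partial^\mu B_\mu=0$. The function $h$ is a free Klein-Gordon field with values in $(T\g)^\perp$. Since $\Psi(t)$ and $A_0(t)$ tend to zero in $L^4$, Theorem \ref{main} gives
\[
\|F_{\mu\nu}-(\partial_\mu B_\nu-\partial_\nu B_\mu)\|_{L^2_x}+\|D_\mu\phi-\partial_\mu h-TB_\mu\|_{L^2_x}\to0\qquad(t\to\infty).
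\]
\end{rmk}

\end{document}
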